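\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\Ha{\mathcal H}
\def\D{\mathcal D}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\Om{\Omega}
\def\e{\varepsilon}
\def\fl{\mathsf f}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\title{Partial Regularity of Optimal Interfaces for Convex Bulk Energies, and Its Failure for Polyconvex Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Minimizers of a two-phase optimal design problem with perimeter penalization and a volume constraint are considered. For scalar states and arbitrary uniformly convex $C^1$ bulk energies with $p$-growth, the reduced boundary of the optimal set is shown to be a $C^{1,\gamma}$ hypersurface, and the rest of the boundary to have dimension less than $n-1$. The energies need not be quadratic, homogeneous or close to each other. The same bound on the singular set is proved for vector-valued states and smooth convex energies with quadratic growth. Convexity cannot be weakened to polyconvexity: for smooth uniformly polyconvex energies of arbitrarily small contrast, the singular set of the interface can have dimension arbitrarily close to $n$.
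\end{abstract}

\section{Introduction and statements}

Let two materials occupy a set $E$ and its complement in a bounded connected open set $\Om\subset\R^n$, $n\ge2$. This paper is about the interface between them when the configuration minimizes
\begin{equation}\label{energy}
\mathcal I(u,E):=\int_\Om\big(F(\nabla u)+\chi_EG(\nabla u)\big)\,dx+P(E,\Om).
\end{equation}
Here $u\in W^{1,p}(\Om;\R^N)$, $p>1$, and $P$ is the perimeter. Each of the two integrands $K=F,G$ is of class $C^1$ and satisfies, with $0<\ell\le L$ and $0\le\mu\le1$,
\begin{equation}
0\le K(\xi)\le L(\mu^2+|\xi|^2)^{\frac p2},\tag{H1}
\end{equation}
\begin{equation}
\int_\Om K(\xi+\nabla\varphi)\,dx\ge\int_\Om\Big(K(\xi)+\ell(\mu^2+|\xi|^2+|\nabla\varphi|^2)^{\frac{p-2}2}|\nabla\varphi|^2\Big)dx\tag{H2}
\end{equation}
for all $\xi\in\R^{N\times n}$ and $\varphi\in C^1_0(\Om;\R^N)$. Condition (H2) is uniform convexity if $N=1$ and uniform quasiconvexity in general. Given $u_0\in W^{1,p}(\Om;\R^N)$ and $0<d<|\Om|$, the problem is
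\begin{equation}
\min\{\mathcal I(u,E):\ u=u_0\text{ on }\partial\Om,\ |E|=d\}.\tag{P}
\end{equation}
We normalize $E$ so that $\partial E\cap\Om$ is the support of its perimeter measure. We write $\partial^*E$ for the reduced boundary, and $\Sing E$ for the relatively closed set of points of $\partial E\cap\Om$ near which $\partial E$ is not a $C^{1,\gamma}$ hypersurface for any $\gamma>0$.

The first result holds under the standing assumptions of Carozza, Fonseca and Passarelli di Napoli \cite{CFP}, with nothing added.

\begin{Thm}\label{A}
Let $N=1$, let $F$ and $G$ satisfy (H1)--(H2), and let $(u,E)$ be a minimizer of (P). Then $\partial^*E\cap\Om$ is relatively open in $\partial E$ and is a $C^{1,\gamma}$ hypersurface for every $\gamma<\frac12$. There is $\e=\e(n,p,\ell,L)>0$ such that
$$\dim_\Ha\big((\partial E\setminus\partial^*E)\cap\Om\big)\le n-1-\e .$$
Moreover $u\in C^{0,1/p'}_{\rm loc}(\Om)$, where $p'=\frac p{p-1}$, and $u\in C^{0,\gamma}_{\rm loc}(\Om\setminus\Sing E)$ for every $\gamma<1$.
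\end{Thm}

The problem goes back to Ambrosio and Buttazzo \cite{AB} and Lin \cite{Lin}, who took $F$ and $G$ to be multiples of $|\xi|^2$. Lin proved that $\Ha^{n-1}(\Sing E)=0$, and Lin and Kohn \cite{LK} treated more general energies of quadratic structure. The bound $\dim_\Ha\Sing E<n-1$ is due to De Philippis and Figalli \cite{DF} and Fusco and Julin \cite{FJ} in the model case, and to Esposito and Lamberti \cite{EL} for quadratic polynomials with variable coefficients. Arroyo-Rabasa \cite{AR} considered quadratic forms of general gradient-type operators. For the planar model case see \cite{Lar,LL}.

General convex energies with $p$-growth were introduced in \cite{CFP}. There it is shown that $u\in C^{0,1/p'}_{\rm loc}$ and $\Ha^{n-1}((\partial E\setminus\partial^*E)\cap\Om)=0$ if $F$ is homogeneous; see also \cite{Lam}. Regularity of $\partial^*E$ is obtained in \cite{CFP} when $G$ is small compared with $F$, which extends \cite{EF}. Without smallness it is obtained only inside an open set of full Lebesgue measure, and such a set could miss the interface entirely. To my knowledge, the existence of even one regular point of the interface was open in the generality of Theorem \ref{A}.

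For vector-valued states we take $p=2$ and assume that $K=F,G$ is of class $C^3$, with
\begin{equation}
|D^2K(\xi)|+(1+|\xi|)|D^3K(\xi)|\le L.\tag{H3}
\end{equation}
Now $u$ may be singular, and even unbounded, inside a single phase \cite{SY}. The bound on the singular set of the interface still holds.

\begin{Thm}\label{B}
Let $N\ge1$ and $p=2$. Let $F$ and $G$ satisfy (H1), (H3) and $D^2F,D^2G\ge\ell\,\mathrm{Id}$. There is $\e=\e(n,N,\ell,L)>0$ such that $\dim_\Ha\Sing E\le n-1-\e$ for every minimizer $(u,E)$ of (P).
\end{Thm}

The natural assumption for $N>1$ is, however, quasiconvexity. Under it, regularity of the interface is again known only in an open set of full Lebesgue measure \cite{CFP2,CEL}. The next theorem shows that the conclusions above are then false. We call $F$ \emph{uniformly polyconvex} if $F-c|\cdot|^2$ is polyconvex for some $c>0$; this implies (H2) with $p=2$.

\begin{Thm}\label{C}
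Let $n\ge2$, $s<n$, $N=48$ and $p=2$. There are a box $\Om\subset\R^n$, a number $\beta_0>0$ and a uniformly polyconvex $F\in C^\infty(\R^{N\times n})$ satisfying (H1)--(H3) with the following property. If $G(\xi)=\beta|\xi|^2$ with $0<\beta\le\beta_0$, then for suitable $u_0$ and $d$ problem (P) has a minimizer $(u,E)$ with
$$\dim_\Ha\big((\partial E\setminus\partial^*E)\cap\Om\big)>s .$$
\end{Thm}

Thus the boundary of an optimal set can have dimension larger than $n-1$, however close the two materials are. For one-phase quasiconvex integrals, the singular set of a minimizer has dimension less than $n$ under standard assumptions \cite{KM,DKMS}, and a singular planar minimizer of a smooth polyconvex integral was recently found by Guerra and Tione \cite{GT}. A one-phase example does not give Theorem \ref{C}, because the unknown set $E$ changes the energy at every scale. What is needed is a large singular set that survives every small \emph{measurable} perturbation of the integrand. This is provided by Proposition \ref{stable}.

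The optimal $\e$ in Theorems \ref{A} and \ref{B} is not determined here. Theorem \ref{C} leaves open whether $\Ha^{n-1}$-almost every point of $\partial^*E$ is regular in the quasiconvex case.

The proofs of Theorems \ref{A} and \ref{B} follow the scheme of \cite{FJ}, in which $u$ is compared with a solution of a flat transmission problem. The main point in Theorem \ref{A} is a decay estimate for that problem. Gradient estimates for nonlinear laminates are known when the Hessian of the integrand is bounded from above as well as from below \cite{BK,Kim}, but (H1)--(H2) give no upper bound. We control the tangential derivatives by combining an integration by parts used in \cite{FF} with the classical device of testing with the solution times a power of its derivative \cite{LU}. The normal derivative is then controlled through the mean flux.

For Theorem \ref{C} we choose the map first and the integrand afterwards, as in \cite{SY,MS}. The gradients of a self-similar map generate a cone, on which we make a uniformly polyconvex function vanish. We use the usual duality between polyconvex functions and measures that commute with minors (see \cite{Mul}), and a parameter that records the position in a Cantor set, as in Smale's solenoid. Stability comes from making the energy stiff on one annulus and soft on the next.

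Section 2 contains the notation and the tools common to Theorems \ref{A} and \ref{B}, which are proved in Sections 3 and 4. The self-similar map is built in Section 5, and Theorem \ref{C} is proved in Section 6.

\section{Notations and Preliminary Results}

The letters $c,C$ denote positive constants that may change from line to line. We set
$$\D_v(x,r):=\fint_{B_r(x)}(1+|\nabla v|^p),\qquad \fl_H(x,r):=\frac{|(E\Delta H)\cap B_r(x)|}{|B_r|},\qquad \fl(x,r):=\min_H\fl_H(x,r),$$
and $\D:=\D_u$. Here $H$ ranges over all half-spaces, including those that contain or miss the ball. We omit the center when it is clear. An \emph{$H$-minimizer} is a map that minimizes $\int(F+\chi_HG)(\nabla v)$ for its own boundary values.

In Sections 2--4, $(u,E)$ is a minimizer of (P) under the assumptions of Theorem \ref{A} or of Theorem \ref{B}, and balls are compactly contained in $\Om$. For $K=F,G$ the function $K-c(\mu^2+|\cdot|^2)^{p/2}$ is convex for some $c>0$. Hence (see \cite[Section 2]{CFP})
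\begin{equation}\label{struct}
\begin{gathered}
\min\{K(\xi),DK(\xi)\cdot\xi\}\ge c|\xi|^p-C,\qquad |DK(\xi)|\le C(1+|\xi|)^{p-1},\\
(DK(\xi)-DK(\eta))\cdot(\xi-\eta)\ge c(\mu+|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .
\end{gathered}
\end{equation}
By \cite[Theorem 6.7]{Giu} there is $q\in(1,\frac32]$, depending only on $n,N,p,\ell,L$, such that
\begin{equation}\label{gehring}
\fint_{B_{r/2}(x)}(1+|\nabla u|^p)^q\le C\,\D(x,r)^q .
\end{equation}
The volume constraint can be replaced by a penalization \cite[Theorem 1.4]{CFP}; the argument comes from \cite{EF} and does not depend on $N$. So there is $\Lambda>0$ such that
\begin{equation}\label{pen}
\mathcal I(u,E)\le\mathcal I(u,A)+\Lambda|A\Delta E|\qquad\text{for every }A\subset\Om .
\end{equation}
In particular
\begin{equation}\label{dev}
\psi(E,B_r(x)):=P(E,B_r(x))-\inf_{A\Delta E\Subset B_r(x)}P(A,B_r(x))\le Cr^n\D(x,r).
\end{equation}

\begin{Thm}[Tamanini \cite{Tam}]\label{tam}
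Let $0<\gamma<\frac12$, and suppose that $\psi(E,B_r(x))\le Cr^{n-1+2\gamma}$ for all $x$ in an open set $O$ and all $r\le r_0$. Then $\partial^*E\cap O$ is a $C^{1,\gamma}$ hypersurface, relatively open in $\partial E$, and $\Ha^s((\partial E\setminus\partial^*E)\cap O)=0$ for $s>n-8$.
\end{Thm}

We shall also use two standard facts on perimeter minimizers (see \cite{Giu2}). First, if $\psi(E_h,B_1)\to0$, then a subsequence of $E_h$ converges in $L^1(B_1)$ to a perimeter minimizer. Second, there are $\e_0,C_0>0$ depending on $n$ such that every perimeter minimizer in $B_1$ satisfies
\begin{equation}\label{dg}
\fl(0,1)\le\e_0\quad\Longrightarrow\quad\fl(0,\theta)\le C_0\,\theta\,\fl(0,1)\quad\text{for }0<\theta\le\tfrac14 .
\end{equation}
Indeed, suppose that the boundary meets $B_{1/4}$. By the density estimates and De Giorgi's theorem it is, in $B_{1/2}$, a minimal graph of small slope over the optimal hyperplane. The second derivatives of such a graph are bounded in the interior by its $L^1$ norm.

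\begin{Lem}\label{comp}
Let $H$ be a half-space and let $v$ be the $H$-minimizer in $B_{r/2}(x)$ with boundary values $u$. Then $\D_v(r/2)\le C\D(r)$ and, with $\kappa:=(1-1/q)/p'$,
\begin{align*}
\fint_{B_{r/2}}(\mu+|\nabla u|+|\nabla v|)^{p-2}|\nabla u-\nabla v|^2
&\le C\D(r)^{\frac1p}\Big(r^{-n}\int_{(E\Delta H)\cap B_{r/2}}(1+|\nabla u|^p)\Big)^{\frac1{p'}}\\
&\le C\,\fl_H(r)^\kappa\,\D(r).
\end{align*}
\end{Lem}

\begin{proof}
The first bound follows from the minimality of $v$. Put $a:=DF+\chi_HDG$. The Euler--Lagrange equations of $u$ and $v$ give
$$\int_{B_{r/2}}\big(a(\nabla u)-a(\nabla v)\big)\cdot\nabla(u-v)=\int_{B_{r/2}}(\chi_H-\chi_E)DG(\nabla u)\cdot\nabla(u-v).$$
Now use \eqref{struct}, H\"older's inequality and \eqref{gehring}.
\end{proof}

\begin{Lem}\label{flat}
Let $0<\theta\le\theta_0:=\min\{\frac14,\frac1{2C_0}\}$ and $\eta>0$. There is $\delta>0$ such that
$$\fl(x,r)\le\e_0,\quad r\D(x,r)\le\delta\qquad\Longrightarrow\qquad\fl(x,\theta r)\le\tfrac12\fl(x,r)+\eta .$$
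\end{Lem}

\begin{proof}
Otherwise there is a sequence of balls with $r\D\to0$ on which the implication fails. Rescale them to $B_1$. By \eqref{dev}, a subsequence of the rescaled sets converges to a perimeter minimizer. Since $\fl$ is continuous under $L^1$ convergence, the limit violates \eqref{dg}.
\end{proof}

\begin{Lem}\label{dim}
For all $x\in\Om$ outside a set of dimension at most $n-q$, both $r\D(x,r)$ and $\fl(x,r)$ tend to $0$ as $r\to0$.
\end{Lem}

\begin{proof}
We have $(r\D(x,r))^q\le Cr^{q-n}\int_{B_r(x)}(1+|\nabla u|^p)^q$. This tends to $0$ outside an $\Ha^{n-q}$-null set \cite[Section 2.4.3]{EG}. If $r\D(x,r)\to0$ and $\fl(x,r)\le\e_0$ for some arbitrarily small radii, then $\fl(x,r)\to0$ by iteration of Lemma \ref{flat}. It therefore suffices to prove that $\Ha^{s}(Z)=0$, where $s:=n-\frac32$, $r_0>0$ is arbitrary, and
$$Z:=\{x:\ r\D(x,r)\to0,\ \ \fl(x,r)>\e_0\text{ for all }r\le r_0\}.$$
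We use Federer's argument. If $\Ha^s(Z)>0$, there are $x\in Z$ and $r_h\to0$ such that the sets $Z_h:=r_h^{-1}(Z-x)\cap B_{1/2}$ satisfy $\Ha^s_\infty(Z_h)\ge c$ (see \cite[Chapter 11]{Giu2}). Along a subsequence, $r_h^{-1}(E-x)$ converges in $B_1$ to a perimeter minimizer $E_\infty$. At a limit point of the sets $Z_h$, the set $E_\infty$ has $\fl\ge\e_0$ at all small scales, so this point is singular. Hence every open cover of $\Sing E_\infty\cap\overline B_{1/2}$ covers $Z_h$ for large $h$. This contradicts $\Ha^s(\Sing E_\infty)=0$.
\end{proof}

\section{Proof of Theorem \ref{A} -- The scalar case}

In this section $N=1$. We begin with the decay estimate for a flat interface.

\begin{Prop}\label{lam}
For every $\gamma>0$ there is $C_\gamma=C(n,p,\ell,L,\gamma)$ such that every $H$-minimizer $v$ in $B_r$ satisfies
$$\D_v(\rho)\le C_\gamma(r/\rho)^\gamma\,\D_v(r)\qquad\text{for }0<\rho\le r .$$
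\end{Prop}

\begin{proof}
For $M\ge1$, the integrands $M^{-p}F(M\cdot)$ and $M^{-p}G(M\cdot)$ satisfy (H1)--(H2) with $\mu/M$ in place of $\mu$. After a rotation, a dilation and a division by $M=\D_v(r)^{1/p}$, we may thus assume that $r=1$, $\D_v(1)\le2$ and $H=\{x_n>h\}$. Write $x=(x',x_n)$ and $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$.

\medskip\noindent{\bf Step 1.} {\it Tangential derivatives.} We claim that
\begin{equation}\label{tang}
\|\nabla'v\|_{L^t(B_{1/2})}\le C_t\qquad\text{for every }t<\infty .
\end{equation}
The function $v$ is a quasi-minimum of $\int(1+|\nabla v|^p)$. After subtracting a constant we therefore have $|v|\le C$ in $B_{7/8}$ \cite[Chapter 7]{Giu}. Let $v^k,F_k,G_k$ be mollifications of $v,F,G$ at scale $1/k$ with an even kernel. Let $\chi_k(x_n)$ be smooth, with $\chi_H\le\chi_k\le1$ and $\chi_k\to\chi_H$ a.e. Choose $\e_k>0$ with $\e_k\int_{B_{3/4}}\langle\nabla v^k\rangle^{p+1}\to0$, and put
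$$f_k(x_n,\xi):=F_k(\xi)+\chi_k(x_n)G_k(\xi)+\e_k\langle\xi\rangle^{p+1}.$$
Let $v_k$ minimize $\int_{B_{3/4}}f_k$ with boundary values $v^k$. For fixed $k$ the Hessian $D^2_\xi f_k$ is comparable to $\langle\xi\rangle^{p-1}\mathrm{Id}$, so $v_k$ is smooth in $B_{3/4}$ by the classical theory \cite{LU}.

By Jensen's inequality $f_k\ge F+\chi_HG$, while $\int f_k(x_n,\nabla v^k)\to\int(F+\chi_HG)(\nabla v)$. By strict convexity it follows that $v_k\rightharpoonup v$ in $W^{1,p}(B_{3/4})$. Comparison with truncations gives $\int_{\{|v_k|>t\}}|\nabla v_k|^p\le C|\{|v_k|>t\}|$ for $t\ge\sup_{B_{3/4}}|v^k|$. So $|v_k|\le C$ by Stampacchia's lemma.

Set $m:=\langle\nabla v_k\rangle$, $w:=m^{p-2}+\e_km^{p-1}$ and $\sigma:=D_\xi f_k(x_n,\nabla v_k)$. With constants $c,C,R$ independent of $k$, we have $\int_{B_{3/4}}wm^2\le C$, $|\sigma|\le Cwm$, and
$$D^2_\xi f_k(x_n,\nabla v_k)\ge cw\,\mathrm{Id},\qquad\sigma\cdot\nabla v_k\ge cwm^2\qquad\text{where }|\nabla v_k|\ge R .$$
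Fix $s<n$, an integer $j\ge0$ and a cut-off function $\eta\in C^\infty_0(B_{3/4})$. Let $z:=(\pm\partial_sv_k-R)_+$, so that $z\le m$. Since $f_k$ does not depend on $x_s$, we have $\partial_s\sigma=D^2_\xi f_k\nabla\partial_sv_k$. Test the equation $\dv\partial_s\sigma=0$ with $\pm\eta^2z^{j+1}$, and integrate by parts in $x_s$ in the term containing $\nabla\eta$. This gives
$$c\int\eta^2wz^j|\nabla z|^2\le\Big|\int\sigma\cdot\partial_s(z^{j+1}\nabla\eta^2)\Big|\le C\int_{\operatorname{spt}\eta}wm\,\big(\eta z^j|\nabla z|+z^{j+1}\big).$$
Hence $\int\eta^2wz^j|\nabla z|^2\le C\int_{\operatorname{spt}\eta}wm^2z^j$. Next test $\dv\sigma=0$ with $v_k\eta^2z^{j+2}$. Since $v_k$ is bounded,
$$c\int\eta^2wm^2z^{j+2}\le C\int wm\,\big(\eta^2z^{j+1}|\nabla z|+\eta z^{j+2}\big).$$
By Young's inequality and the previous estimate,
$$\int\eta^2wm^2z^{j+2}\le C\int\eta^2wz^j|\nabla z|^2+C\int_{\operatorname{spt}\eta}wz^{j+2}\le C(j,\eta)\int_{\operatorname{spt}\eta}wm^2z^j .$$
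Starting from $j=0$, finitely many iterations bound $\int_{B_{1/2}}z^j$ for any even $j$, uniformly in $k$. This proves \eqref{tang}.

\medskip\noindent{\bf Step 2.} {\it The normal derivative.} We claim that, for $0<\theta<\frac18$ and $\rho\le1$,
\begin{equation}\label{normal}
\D_v(\theta\rho)\le C_1\D_v(\rho)+C_\theta\fint_{B_\rho}|\nabla'v|^p,
\end{equation}
where $C_1$ does not depend on $\theta$. Normalizing again, we may take $\rho=1$ and $\D_v(1)\le2$. Put $\delta:=\|\nabla'v\|_{L^p(B_1)}$ and $\sigma:=(DF+\chi_HDG)(\nabla v)$. Fix a smooth $\eta(x')\ge0$ with integral $1$ and support in $\{|x'|<\frac12\}$. For $|x_n|<\frac12$ let
$$\bar v(x_n):=\int\eta v\,dx',\qquad\bar\sigma(x_n):=\int\eta\sigma_n\,dx'.$$
By Poincar\'e's inequality, $v-\bar v$ has $L^p$ norm at most $C\delta$ on $\{|x'|,|x_n|<\frac12\}$. The equation $\dv\sigma=0$ gives $\bar\sigma'=\sum_{s<n}\int\sigma_s\partial_s\eta\,dx'$. So $\bar\sigma$ is bounded in $W^{1,1}$, and $|\bar\sigma|\le C$.

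Let $\zeta(x_n)$ be a cut-off function equal to $1$ for $|x_n|\le2\theta$ and to $0$ for $|x_n|\ge4\theta$. Testing with $\eta\zeta(v-\bar v)$ we get
$$\int\eta\zeta\,\sigma\cdot\nabla v\le\int\zeta\,\bar\sigma\,\bar v'\,dx_n+C_\theta\delta .$$
By \eqref{struct} and Jensen's inequality, the left side is at least $c\int\zeta|\bar v'|^pdx_n-C\theta$. Thus, by Young's inequality, $\int_{-2\theta}^{2\theta}|\bar v'|^p\le C\theta+C_\theta\delta^p$. Caccioppoli's inequality now yields
$$\D_v(\theta)\le C+\frac C{\theta^p}\fint_{B_{2\theta}}|v-\bar v(0)|^p\le C+\frac C\theta\int_{-2\theta}^{2\theta}|\bar v'|^p+C_\theta\delta^p\le C+C_\theta\delta^p,$$
which is \eqref{normal}.

\medskip\noindent{\bf Step 3.} {\it Iteration.} Choose $\theta$ with $C_1\le\theta^{-\gamma/2}$. By \eqref{tang}, the last term in \eqref{normal} is at most $C\rho^{-\gamma}$ for $\rho\le\frac12$. So $\varphi(\rho):=\rho^\gamma\D_v(\rho)$ satisfies $\varphi(\theta\rho)\le\theta^{\gamma/2}\varphi(\rho)+C$, and is therefore bounded.
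\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For all $\xi,\eta$ we have $|\xi|^p\le C(1+|\eta|^p)+C(\mu+|\xi|+|\eta|)^{p-2}|\xi-\eta|^2$. Hence Lemma \ref{comp} and Proposition \ref{lam} give, for every half-space $H$, every $\gamma\in(0,1)$ and every $\theta\le\frac12$,
\begin{equation}\label{main}
\D(x,\theta r)\le C_\gamma\theta^{-\frac\gamma2}\D(x,r)+C\theta^{-n}\D(x,r)^{\frac1p}\Big(r^{-n}\int_{(E\Delta H)\cap B_{r/2}(x)}(1+|\nabla u|^p)\Big)^{\frac1{p'}}.
\end{equation}
Given $\gamma$, fix $\theta\le\theta_0$ with $C_\gamma\theta^{-\gamma/2}\le\frac12\theta^{-\gamma}$.

\medskip\noindent{\bf Step 1.} {\it H\"older continuity.} Taking $A=E\setminus B_r(x)$ in \eqref{pen}, we find $\int_{E\cap B_r(x)}(1+|\nabla u|^p)\le Cr^{n-1}$ for $r\le1$. Use \eqref{main} with a half-space that misses $B_r(x)$. By Young's inequality,
$$\D(x,\theta r)\le\theta^{-\gamma}\D(x,r)+C/r .$$
So $r\D(x,r)$ is bounded, locally uniformly in $x$. Morrey's lemma gives $u\in C^{0,1/p'}_{\rm loc}(\Om)$.

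\medskip\noindent{\bf Step 2.} {\it Decay near flat points.} For the optimal $H$, the last term of \eqref{main} is at most $C\theta^{-n}\fl(x,r)^\kappa\D(x,r)$. So there is $\e_1\le\e_0$ such that
\begin{equation}\label{step}
\fl(x,r)\le\e_1\quad\Longrightarrow\quad\D(x,\theta r)\le\theta^{-\gamma}\D(x,r).
\end{equation}
Let $\delta$ be given by Lemma \ref{flat} for $\eta=\e_1/2$. Let $\Om_0$ be the set of points $x$ at which $\fl(x,r)\to0$. If $x\in\Om_0$, then $r\D(x,r)\to0$ by \eqref{step}. Hence there is $r>0$ such that
$$\fl(y,r)\le\e_1\quad\text{and}\quad r\D(y,r)\le\delta\qquad\text{for all $y$ near $x$.}$$
By \eqref{step} and Lemma \ref{flat}, this pair of inequalities passes from $r$ to $\theta r$, and so to every $\theta^jr$. Thus $\D(y,\rho)\le C\rho^{-\gamma}$ for $y$ near $x$ and $\rho\le r$.

\medskip\noindent{\bf Step 3.} {\it Conclusion.} By \eqref{dev}, Theorem \ref{tam} applies near every point of $\Om_0$, with exponent $\frac{1-\gamma}2$. By Morrey's lemma, $u$ is of class $C^{0,1-\gamma/p}$ there. The set $\Om_0$ does not depend on $\gamma$. It contains $\Om\setminus\partial E$ and, by De Giorgi's blow-up theorem, $\partial^*E\cap\Om$. Finally $\dim_\Ha(\Om\setminus\Om_0)\le n-q$ by Lemma \ref{dim}. The theorem follows with $\e=q-1$.
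\end{proof}

\section{Proof of Theorem \ref{B} -- The convex vectorial case}

Proposition \ref{lam} is false for systems. We replace it by a conditional decay estimate and a covering argument.

Let $H$ be a half-space with normal $\nu$. By uniform convexity, for each matrix $\xi$ there is a unique matrix $\Pi_\nu\xi=\xi+a\otimes\nu$ such that $D(F+G)(\Pi_\nu\xi)\nu=DF(\xi)\nu$. The map $\Pi_\nu$ is a bi-Lipschitz bijection, $1+|\Pi_\nu\xi|$ is comparable to $1+|\xi|$, and
\begin{equation}\label{pinu}
|\Pi^{\pm1}_\nu\xi-\Pi^{\pm1}_{\nu'}\xi|\le C|\nu-\nu'|(1+|\xi|).
\end{equation}
Let $\xi_H$ be the field equal to $\Pi_\nu\xi$ in $H$ and to $\xi$ outside $H$. Define the excess
$$X_H(v,B):=\min_\xi\fint_B|\nabla v-\xi_H|^2 .$$
It is comparable to the mean square oscillation on $B$ of the field $\Xi_v$ that equals $\Pi_\nu^{-1}\nabla v$ in $H$ and $\nabla v$ outside $H$. If $\xi$ is optimal for $B_r$, the triangle inequality gives
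\begin{equation}\label{size}
X_H(v,B_r)\le c\,\theta^n\D_v(r)\quad\Longrightarrow\quad C^{-1}\le\frac{\D_v(\rho)}{1+|\xi|^2}\le C\quad\text{for }\theta r\le\rho\le r,
\end{equation}
with $c,C$ independent of $\theta\in(0,1)$.

\begin{Lem}\label{sys}
Let $v$ be an $H$-minimizer in $B_r$. Then
$$r^2\fint_{B_{r/2}}|\nabla\Xi_v|^2\le CX_H(v,B_r).$$
Moreover, for each $\theta<\frac14$ there is $\e(\theta)>0$ such that $X_H(v,B_r)\le\e(\theta)\D_v(r)$ implies $X_H(v,B_{\theta r})\le C\theta^2X_H(v,B_r)$, with $C$ independent of $\theta$.
\end{Lem}

\begin{proof}
Take $\nu=e_n$, and let $\sigma_1,\dots,\sigma_n$ be the columns of $(DF+\chi_HDG)(\nabla v)$. By difference quotients, for $s<n$ the map $\partial_sv$ is in $W^{1,2}_{\rm loc}$ and solves $\dv(\mathbb A\nabla\partial_sv)=0$, where $\mathbb A:=(D^2F+\chi_HD^2G)(\nabla v)$. Since $\partial_n\sigma_n=-\sum_{s<n}\partial_s\sigma_s$, we also have $|\nabla\sigma_n|\le C|\nabla\nabla'v|$. The field $\Xi_v$ has tangential columns $\nabla'v$ and satisfies $DF(\Xi_v)e_n=\sigma_n$. It is thus a Lipschitz function of $(\nabla'v,\sigma_n)$, and $|\nabla\Xi_v|$ is comparable to $|\nabla\nabla'v|$. The first claim now follows from Caccioppoli's inequality for $\partial_sv$.

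Suppose that $X_H(v,B_r)\le\e\D_v(r)$ with $\e$ small. Let $\xi$ be optimal and put $\mathbb A_0:=(D^2F+\chi_HD^2G)(\xi_H)$. By (H3) and \eqref{size}, $\fint_{B_r}|\mathbb A-\mathbb A_0|^2\le C\e$. Since $\mathbb A_0$ depends only on $x_n$, solutions of $\dv(\mathbb A_0\nabla w)=0$ satisfy the interior Lipschitz estimate \cite{CKV}. Compare $\partial_sv$ with the solution that has the same values on $\partial B_{r/4}$, and use the higher integrability of $\nabla\partial_sv$. For some $\kappa'>0$ we obtain
$$\int_{B_{\theta r}}|\nabla\partial_sv|^2\le C(\theta^n+\e^{\kappa'})\int_{B_{r/2}}|\nabla\partial_sv|^2 .$$
If $\e^{\kappa'}\le\theta^n$, the second claim follows from the first and Poincar\'e's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Call a ball $B_r(x)$ \emph{good} if, for some half-space $H$,
\begin{equation}\label{good}
\fl_H(x,r)<\e_1,\qquad X_H(u,B_r(x))<\e_2\D(x,r),\qquad r\D(x,r)<\delta .
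\end{equation}
The small constants $\theta,\e_2,\e_1,\delta$ will be chosen in this order.

\medskip\noindent{\bf Step 1.} {\it If $B_r(x)$ is good, so is $B_{\theta r}(x)$.} For small $\e_2$, \eqref{size} shows that $\D(\theta r)$ and $\D(r)$ are comparable, with constants independent of $\theta$. For small $\theta$ we get $\D(\theta r)\le\theta^{-1/2}\D(r)$, so the third condition persists. Let $v$ be as in Lemma \ref{comp}. If $\e_1^\kappa\le\e_2$, then $X_H(v,B_{r/2})\le C\e_2\D(r)\le C\e_2\D_v(r/2)$. Lemmas \ref{sys} and \ref{comp} then give
$$X_H(u,B_{\theta r})\le C\big(\theta^2\e_2+\theta^{-n}\e_1^\kappa\big)\D(\theta r).$$
For small $\delta$, Lemma \ref{flat} provides a half-space $H'$ with $\fl_{H'}(\theta r)<\e_1$. The set $H\Delta H'$ fills at most the fraction $2\theta^{-n}\e_1$ of $B_{\theta r}$.

Let $\xi_H$ be optimal in $B_{\theta r}$. Choose $\xi'$ so that $\xi'_{H'}$ and $\xi_H$ have the same value in the phase which, for $H$, fills at least half of this ball. As $\e_1\to0$, either the other phase fills a vanishing fraction of the ball, or the normals of $H$ and $H'$ approach each other. By \eqref{pinu}, in both cases $\fint_{B_{\theta r}}|\xi_H-\xi'_{H'}|^2\le o(1)\D(\theta r)$. Therefore
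$$X_{H'}(u,B_{\theta r})\le\big(C\theta^2\e_2+o(1)\big)\D(\theta r)<\e_2\D(\theta r)$$
for small $\theta$ and $\e_1$, and the claim is proved.

The conditions \eqref{good} are open with respect to $x$. So near the center of a good ball we have $\D(y,\rho)\le C\rho^{-1/2}$, and Theorem \ref{tam} applies.

\medskip\noindent{\bf Step 2.} {\it Points that are not centers of good balls.} Let $\eta<\delta$ be a small constant. For $r_0>0$, let $Z$ be the set of points $x$ that are not centers of good balls and satisfy $\fl(x,r)+r\D(x,r)\le\eta$ for all $r\le r_0$. By Lemma \ref{dim} and Step 1, it suffices to show that $\dim_\Ha Z\le n-\frac32$.

Write $e(B):=\int_B(1+|\nabla u|^2)$. Let $x\in Z$, $r\le r_0$ and $\tau<\frac18$. Let $H$ be optimal for $\fl(x,r)$, and let $v$ be as in Lemma \ref{comp}. Take a maximal $\tau r/8$-separated subset $\{x_i\}$ of $Z\cap B_{r/8}(x)$. The balls $B_i:=B_{\tau r}(x_i)$ lie in $B_{r/4}(x)$ and have bounded overlap. If $\eta<\tau^n\e_1$, each $B_i$ satisfies the first and third conditions in \eqref{good} with this $H$, and hence violates the second. By Poincar\'e's inequality,
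$$\e_2\,e(B_i)\le|B_i|X_H(u,B_i)\le C\int_{B_i}\big(|\nabla u-\nabla v|^2+\tau^2r^2|\nabla\Xi_v|^2\big).$$
Summing over $i$ and using Lemmas \ref{comp} and \ref{sys}, we get
$$\sum_ie(B_i)\le C\e_2^{-1}(\eta^\kappa+\tau^2)\,e(B_r(x))\le\tau^{3/2}e(B_r(x)),$$
once $\tau$ and then $\eta$ are fixed small enough. The balls $B_{\tau r/8}(x_i)$ cover $Z\cap B_{r/8}(x)$, so the construction can be repeated in each $B_i$. After $j$ steps, $Z\cap B_{r/8}(x)$ is covered by balls of radius $\tau^jr$ whose volumes add up to at most $\tau^{3j/2}e(B_r(x))$. Thus $\dim_\Ha Z\le n-\frac32$.
\end{proof}

\section{A self-similar map and its integrand}

In this section $n=2$ and $Q_r:=(-r,r)^2$. A \emph{null form} is a linear combination of $2\times2$ minors. Homogeneous means positively homogeneous. Constants may depend on the large integer $k$ fixed below.

\medskip\noindent{\bf The Cantor set.} Put
$$\lambda:=\frac1{1000k},\qquad\Gamma:=\{0\}\cup\Big\{\frac18+\frac l{10k}:\ l=1,\dots,k\Big\},\qquad m:=(k+1)^2 .$$
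Let $z_1=0,z_2,\dots,z_m$ be the points of $\Gamma\times\Gamma$, and set
$$S_jx:=z_j+\lambda x,\qquad a_1:=4\lambda^{-1/2},\qquad a_j:=2\quad(j\ge2).$$
For large $k$ we have $m\lambda\ge4$, and the discs $B_{10a_j\lambda}(z_j)$ are disjoint and compactly contained in $Q_{1/4}$. In particular $\sum_j\lambda^2a_j^2<1$. Note that $S_j(\overline Q_6)\subset B_{9\lambda}(z_j)$. Let $\Sigma$ be the attractor of the maps $S_j$. Its projections on the two axes are null sets.

Let $J:=[-1,1]$. Choose increasing affine maps $\varsigma_j$ of $\R$ such that the intervals $\varsigma_j(J)$ are disjoint and contained in $(-1,1)$. Put $J_1:=\bigcup_j\varsigma_j(J)$ and $J_2:=\bigcup_j\varsigma_j(J_1)$. Then $J_2\subset\operatorname{int}J_1$ and $\varsigma_j(J_2)\subset\operatorname{int}J_2$. For a word $I=j_1\dots j_l$, possibly empty, write
$$|I|=l,\qquad S_I=S_{j_1}\circ\dots\circ S_{j_l},\qquad\varsigma_I=\varsigma_{j_l}\circ\dots\circ\varsigma_{j_1},\qquad a_I=a_{j_1}\cdots a_{j_l}.$$

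\noindent{\bf Two auxiliary fields.} For $e=1,2$ let $R_e$ be a smooth map of the plane that is the identity outside the discs and has the form $z_j+g(|x-z_j|)\frac{x-z_j}{|x-z_j|}$ in the $j$-th disc. We take $g(r)=a_j^er$ for $r\le9\lambda$ and $g(r)=r$ near $r=10a_j\lambda$. We can arrange that $g'>0$ if $e=1$ and $(rg)'>0$ if $e=2$. Then $\nabla R_1$ is symmetric and positive definite, and $\dv R_2>0$. Let $Y$ be a smooth divergence-free field, supported in the discs and equal to $z_j$ on $B_{9\lambda}(z_j)$.

Set $\Phi:=R_1$ and $X:=R_2-Y$ on $Q_6\setminus\bigcup_jS_j(\overline Q_{1/4})$, and extend these fields to $Q_6\setminus\Sigma$ by
$$\Phi(S_jx)=z_j+\lambda a_j\Phi(x),\qquad X(S_jx)=\lambda a_j^2X(x).$$
This is consistent because $\Phi(x)=X(x)=x$ outside $Q_{1/4}$. Both fields are smooth in $Q_6\setminus\Sigma$, $\nabla\Phi$ is symmetric and positive definite, and $\dv X>0$.

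\medskip\noindent{\bf Four charts.} Let
$$Y_1:=\{y\in[-4,4]:\dist(y,\Gamma)\ge5\lambda\},\qquad Y_2:=\{y:\tfrac\lambda2\le\dist(y,\Gamma)\le5\lambda\}.$$
Let $Z_1,\dots,Z_4$ be the two \emph{vertical} sets $Y_l\times[-4,4]$ and the two \emph{horizontal} sets $[-4,4]\times Y_l$. Their union is $D:=\overline Q_4\setminus\bigcup_jS_j(Q_{1/2})$. Put $\eta:=\lambda/20$, and let $Z_i^l$, $1\le l\le4$, be the closed $l\eta$-neighborhood of $Z_i$ in the maximum norm. It is a disjoint union of rectangles, one for each rectangle of $Z_i$. Looking at the coordinate that ranges in $Y_1$ or $Y_2$, we see that
\begin{equation}\label{wander}
Z_i^4\cap S_j(\overline Q_{1/4})=\emptyset\quad\text{for all }j,\qquad Z_i^4\cap S_I(Z_i^4)=\emptyset\quad\text{for }|I|\ge1 .
\end{equation}
Choose smooth functions $b_j$ with $b_j=\delta_{jl}$ on $\varsigma_l(J)$. If $\varphi(x,\tau)$ is smooth and vanishes for $x\notin Z_i^4$, define on $(Q_6\setminus\Sigma)\times\R$ the locally finite sum
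$$\varphi^\#(x,\tau):=\sum_I\lambda^{|I|}a_I\,\varphi(S_I^{-1}x,\varsigma_I\tau)+\sum_j\frac{b_j(\tau)}{\lambda a_j}\,\varphi(S_jx,\varsigma_j^{-1}\tau).$$
By \eqref{wander}, $\varphi^\#=\varphi$ for $x\in Z_i^4$, and $\varphi^\#(S_jx,\tau)=\lambda a_j\varphi^\#(x,\varsigma_j\tau)$ for $\tau\in J$.

We also need to collapse a rectangle $R$ inside a larger rectangle $R'$. Consider
$$x\mapsto\big(x_1,\ x_2+\chi(x_1)(\vartheta(x_2)-x_2)\big).$$
Here $\chi$ is a cut-off function between the horizontal sides of $R$ and $R'$. The function $\vartheta$ is smooth and nondecreasing, maps the vertical side of $R$ to its midpoint, and is the identity outside the vertical side of $R'$. This \emph{vertical collapse} maps $R'$ into itself, is the identity outside $R'$, and has nonnegative Jacobian. Horizontal collapses are defined in the same way. The composition of the two is constant on $R$.

\medskip\noindent{\bf The map.} For each $i=1,\dots,4$ we define twelve scalar functions, in four blocks.
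\begin{itemize}
\item $\pi_i:=(\chi_i\pi)^\#$, where $\pi(x,\tau):=(x_1,x_2,\tau x_1,\tau x_2,\frac12x_1^2,x_1x_2,\frac12x_2^2)$. The cut-off function $\chi_i$ equals $1$ near $Z_i^3$ and is supported in $Z_i^4$.
\item $\phi_i:=\Phi+(\Phi\circ\kappa_i-\Phi)^\#$, where $\kappa_i$ collapses each rectangle of $Z_i^2$ to a point inside the corresponding rectangle of $Z_i^3$.
\item $g_i:=\Phi_e+(\Phi_e\circ\kappa_i'-\Phi_e)^\#$, where $e=2$ if $Z_i$ is vertical and $e=1$ otherwise. The map $\kappa'_i$ collapses each rectangle of $Z_i^1$ in the direction $x_e$ only, inside the corresponding rectangle of $Z_i^2$.
\item $\psi_i:=(\rho_iX_0)^\#$, where $X_0:=(\chi-\sum_j\chi\circ S_j^{-1})X$ and $\chi\in C_0^\infty(Q_4)$ equals $1$ on $Q_{1/2}$. The smooth functions $\rho_i$ are supported in $Z_i^1$, and $\sum_i\rho_i=1$ on $D\supset\operatorname{spt}X_0$.
\end{itemize}
Let $U:=(\pi_i,\phi_i,g_i,\psi_i)_{i=1}^4$. This map has values in $\R^{48}$ and satisfies
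\begin{equation}\label{self}
\nabla U(S_jx,\tau)=a_j\nabla U(x,\varsigma_j\tau)\qquad(x\in Q_6\setminus\Sigma,\ \tau\in J),
\end{equation}
where $\nabla$ acts on $x$. So $\int_{Q_5}|\nabla U|^2\le C\sum_I\lambda^{2|I|}a_I^2<\infty$. Almost every line parallel to an axis misses $\Sigma$, and hence $U(\cdot,\tau)$ is bounded in $W^{1,2}(Q_5)$ for $\tau\in J$.

When $i$ is fixed, $\xi^\pi,\xi^\phi,\xi^g,\xi^\psi$ denote the corresponding blocks of rows of $\xi\in\R^{48\times2}$, and similarly for maps. Let $V\subset\R^{7\times2}$ be the four-dimensional space of the matrices $\mathsf L(t,s,y)$ with rows
$$(t,0),\ (0,t),\ (s,0),\ (0,s),\ (y_1,0),\ (y_2,y_1),\ (0,y_2).$$
Then $t\nabla\pi(x,\tau)=\mathsf L(t,t\tau,tx)$, and
\begin{equation}\label{minors}
t^2,\ s^2,\ y_1^2,\ y_2^2,\ ts,\ ty_1,\ ty_2\quad\text{are minors of }\mathsf L(t,s,y).
\end{equation}
Define the cones
\begin{align*}
\K&:=\{t\nabla U(x,\tau):\ t\ge0,\ x\in\overline Q_5\setminus\Sigma,\ \tau\in J_1\},\\
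\K_0&:=\{t\nabla U(x,\tau):\ t\ge0,\ x\in\overline Q_4\setminus\Sigma,\ \tau\in J_2\},\\
\M_i&:=\{t\nabla U(x,\tau):\ t\ge0,\ x\in Z_i^3,\ \tau\in J\}.
\end{align*}
By \eqref{self}, the cones $\K$ and $\K_0$ do not change if we require $x\notin\bigcup_jS_j(Q_4)$. Then $(x,\tau)$ ranges in a compact set, and in the case of $\K_0$ we have $x\in D$.

\begin{Lem}\label{cone}
The cones $\K$ and $\K_0$ are closed, and there is a null form $q_*$ with $q_*(B)\ge c|B|^2$ on $\K$. For each $i$ the following hold.
\begin{itemize}
\item[(a)] If $B,B'\in\M_i$, then $B^\pi\in V$ and $|B-B'|\le C|B^\pi-B'^\pi|$.
\item[(b)] If $B\in\K$, then $\det B^\phi\ge0$. If $B\in\K\setminus\M_i$, then $\det B^\phi\ge c|B|^2$.
\item[(c)] If $B\in\K$, then $B^\phi=0$ or $B^\psi=0$. Moreover $|B^\phi|\le CB^g_e$, where $B^g_e$ is the $e$-th entry of the row $B^g$.
\item[(d)] Let $A=\nabla U(x_0,\tau_0)$ with $x_0\in Z_i^1$ and $\tau_0\in J_2$. Near $A$, the cone $\K$ is a smooth manifold, which $B\mapsto B^\pi$ maps diffeomorphically onto an open subset of $V$. Moreover $A^\phi=0$, and for all $B\in\K$
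\begin{equation}\label{key}
|B-A|^2\le C\big(|B^\pi-A^\pi|^2+\det B^\phi\big),\qquad\dist^2(B^\pi,V)\le C\det B^\phi .
\end{equation}
\end{itemize}
\end{Lem}

\begin{proof}
Fix $\tau\in\varsigma_j(J)$. By the \emph{copies} of a set $Z\subset Z_i^4$ we mean the sets $S_I(Z)$ and $Q_6\cap S_j^{-1}(Z)$. They are disjoint by \eqref{wander}. If $\varphi$ is supported in $Z$, then $\varphi^\#(\cdot,\tau)$ vanishes outside the copies. At a point of a copy, $\nabla U(\cdot,\tau)$ is by \eqref{self} a positive multiple of $\nabla U(x',\tau')$, where $x'$ is the corresponding point of $Z$ and $\tau'\in J$.

Let $q_*(\xi)$ be the sum over $i$ of $\det(\xi^{\psi,1},\xi^{\pi,2})-\det(\xi^{\psi,2},\xi^{\pi,1})$, where the second superscript is the number of the row. On $Z_i^1$, the $i$-th term of $q_*(\nabla U)$ equals $\dv(\rho_iX_0)$. Summing over $i$ and over the copies, we obtain
$$q_*(\nabla U)=\dv\Big(\sum_I\lambda^{|I|}a_I^2\,X_0\circ S_I^{-1}+\frac{X_0\circ S_j}{\lambda a_j^2}\Big)=\dv\big(\chi X+(1-\chi)X\big)=\dv X>0,$$
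since the sum over $I$ telescopes. In particular $\nabla U\neq0$, and the first assertions follow by compactness.

On $\M_i$ we have $B^\pi=\mathsf L(t,t\tau,tx)$, and $\nabla U$ is Lipschitz on $Z_i^3\times J$. This gives (a). On the copies of $Z_i^3$ we have $\nabla U\in\M_i$ and $\det\nabla\phi_i\ge0$, while outside them $\nabla\phi_i=\nabla\Phi$. This gives (b). On the copies of $Z_i^2$ we have $\nabla\phi_i=0$ and $\partial_eg_i\ge0$, while outside them $\nabla\psi_i=0$ and $\partial_eg_i=\partial_e\Phi_e>0$. This gives (c).

In (d), $A^\phi=0$ by construction. By (b), any $B\in\K$ close to $A$ lies in $\M_i$. Its block $B^\pi$ then shows that $B=t\nabla U(x,\tau)$ with $(t,x,\tau)$ close to $(1,x_0,\tau_0)$. Conversely, all such matrices lie in $\K$, because $J_2\subset\operatorname{int}J_1$. This proves the first part of (d). For $B\in\M_i$, \eqref{key} follows from (a). For the other $B$ it follows from (b) and from $|A|\le C|A^\pi|\le C|B^\pi-A^\pi|+C|B|$.
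\end{proof}

Let $\mathcal G$ be the convex cone of functions $g_0+q$, where $q$ is a null form and $g_0$ is convex, $2$-homogeneous and smooth away from $0$.

\begin{Lem}\label{sep}
For every $A\notin\K_0$ there is $g\in\mathcal G$ with $g(A)>0$ and $g<0$ on $\K_0\setminus\{0\}$.
\end{Lem}

\begin{proof}
Let $S:=\K_0\cap\{|\xi|=1\}$. If the claim fails, the cone $\{(-g|_S,g(A)):g\in\mathcal G\}$ misses the open cone of strictly positive elements of $C(S)\times\R$. By the Hahn--Banach theorem there are a measure $\nu\ge0$ on $S$ and a number $a\ge0$, not both zero, such that $\bar A:=aA$ satisfies
\begin{equation}\label{jensen}
g(\bar A)\le\int g\,d\nu\qquad\text{for all }g\in\mathcal G .
\end{equation}
Equality holds for null forms. The choice $g=|\cdot|^2$ shows that $\nu\ne0$. Hence $q_*(\bar A)>0$, and so $a>0$.

Suppose that $\nu(S\setminus\M_i)>0$ for some $i$. Then $\det\bar A^\phi>0$ by Lemma \ref{cone}(b). By Lemma \ref{cone}(c), every minor formed from a row of the block $\phi$ and a row of the block $\psi$ vanishes on $S$, and hence at $\bar A$. It follows that $\bar A^\psi=0$. This cannot happen for all four values of $i$, since $q_*(\bar A)>0$.

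So $\nu$ is concentrated on some $\M_i$, where we write $B^\pi=\mathsf L(t,s,y)$ with $t>0$. Taking $g(\xi)=\dist^2(\xi^\pi,V)$ we find $\bar A^\pi=\mathsf L(\bar t,\bar s,\bar y)$. By \eqref{minors}, $\bar t^{\,2}=\int t^2d\nu>0$ and
$$\int\big((\bar ts-\bar st)^2+|\bar ty-\bar yt|^2\big)\,d\nu=0 .$$
Thus $s/t$ and $y/t$ are constant $\nu$-a.e. By Lemma \ref{cone}(a), $\nu$ is concentrated at one point. So \eqref{jensen} reads $g(\bar A)\le g(B)$ for some $B\in\K_0$.

For any matrix $M$, the function $(M\cdot\xi)_+^2$ is a pointwise limit of elements of $\mathcal G$, obtained by mollifying with respect to $M$. Hence $(M\cdot\bar A)_+\le(M\cdot B)_+$ for all $M$. So $\bar A$ is a nonnegative multiple of $B$, and $A\in\K_0$, a contradiction.
\end{proof}

For $\alpha\in\R$, say that $f$ is \emph{$\alpha$-polyconvex at $A$} if there are a matrix $M$ and a null form $q$ such that
$$f(A+\zeta)\ge f(A)+M\cdot\zeta+q(\zeta)+\alpha|\zeta|^2\qquad\text{for all }\zeta .$$
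This holds at every $A$ if and only if $f-\alpha|\cdot|^2$ is polyconvex \cite[Theorem 5.6]{Dac}.

\begin{Prop}\label{integrand}
Let $f$ be $2$-homogeneous and smooth away from $0$, with $f\ge\dist^2(\cdot,\K)$ and $f=0$ on $\K_0$. Then there is a uniformly polyconvex function $W\ge f$ that is $2$-homogeneous, smooth away from $0$, and equal to $f$ in a neighborhood of $\K_0\setminus\{0\}$.
\end{Prop}

\begin{proof}
{\bf Step 1.} {\it Near $\K_0$.} By \eqref{minors}, some null form $q_V$ is positive definite on $V$. Hence $|\zeta|^2\le Cq_V(\zeta)+C'\dist^2(\zeta,V)$ on $\R^{7\times2}$. Let $A$ be as in Lemma \ref{cone}(d). Since $A^\pi\in V$ and $A^\phi=0$, \eqref{key} provides a null form $q_i$ with $|B-A|^2\le q_i(B-A)$ for all $B\in\K$. Taking for $B$ a point of $\K$ nearest to $\xi$, we deduce that
$$|\xi-A|^2\le2q_i(\xi-A)+C\dist^2(\xi,\K)\le2q_i(\xi-A)+Cf(\xi)\qquad\text{for all }\xi .$$
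So $f$ is $2\alpha$-polyconvex at every point of $\K_0\setminus\{0\}$, for some $\alpha>0$.

Let $R(A,\zeta):=f(A+\zeta)-f(A)-Df(A)\cdot\zeta$. As $A'\to A\ne0$, the quotient $|R(A',\zeta)-R(A,\zeta)|/|\zeta|^2$ tends to $0$ uniformly in $\zeta$. For $|\zeta|\le|A|/2$ this follows from the continuity of $D^2f$, and for the other $\zeta$ from the Lipschitz continuity of $Df$. Therefore $f$ is $\alpha$-polyconvex at every point of an open cone $\mathcal O\supset\K_0\setminus\{0\}$. It is $(-C)$-polyconvex everywhere, since $D^2f$ is bounded.

\medskip\noindent{\bf Step 2.} {\it Away from $\K_0$.} By Lemma \ref{sep} and compactness, there are finitely many $\gamma_l\in\mathcal G$ and $\e>0$ such that $\max_l\gamma_l>0$ outside $\mathcal O\cup\{0\}$ and $\gamma_l\le-3\e|\cdot|^2$ on $\K_0$. Let $\rho$ be a smooth probability density supported in $(\e,2\e)$, and put
$$\Theta(\xi):=\sum_l\int\big(\gamma_l(\xi)+t|\xi|^2\big)_+\,\rho(t)\,dt .$$
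This function is nonnegative, $2$-homogeneous and smooth away from $0$, and it vanishes near $\K_0\setminus\{0\}$. The function $(\gamma_l+t|\cdot|^2)_+$ is $t$-polyconvex at the points where it is positive, and $0$-polyconvex at the others. So $\Theta$ is $0$-polyconvex everywhere and $\e$-polyconvex outside $\mathcal O\cup\{0\}$.

For a large constant $C$, the function $W:=f+C\Theta$ is thus $\alpha$-polyconvex at every $A\neq0$. Letting $\zeta\to\infty$ along rays in one of these inequalities, we get the same property at $A=0$.
\end{proof}

\section{Proof of Theorem \ref{C} -- Failure of partial regularity}

We keep the notation of Section 5, and write $\mathcal C:=Q_1\setminus Q_{3/4}$. The first lemma carries information from $\mathcal C$ to the next generation of the Cantor set.

\begin{Lem}\label{rigid}
For all $v\in W^{1,2}(Q_1;\R^{48})$ and $\tau\in J_2$,
$$\int_{D\cap Q_{1/2}}|\nabla v-\nabla U(\cdot,\tau)|^2\le C\delta^2,\quad\text{where}\quad\delta^2:=\int_{Q_1}\dist^2(\nabla v,\K)+\int_{\mathcal C}|v-U(\cdot,\tau)|^2 .$$
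\end{Lem}

\begin{proof}
It suffices to treat one rectangle of one of the sets $Z_i\cap\overline Q_{1/2}$. Suppose that $Z_i$ is vertical and the rectangle is $[a,b]\times[-\frac12,\frac12]$; the horizontal case is the same. Put $w:=v-U(\cdot,\tau)$. Let $B(x)$ be a measurable choice of a point of $\K$ nearest to $\nabla v(x)$, and let $\Delta:=|\nabla v-B|$.

On the strip $(a-\eta,b+\eta)\times(-1,1)\subset Z_i^1$ we have $\nabla U^\phi=0$ and $\partial_2U^g=0$. There Lemma \ref{cone}(c) gives $|\nabla w^\phi|\le C\partial_2w^g+C'\Delta$. Multiply by a cut-off function of $x_2$ that equals $1$ for $|x_2|\le\frac9{10}$, and integrate by parts over the strip. The derivative of the cut-off function is supported in $\mathcal C$, so
$$\int_{(a-\eta,b+\eta)\times(-\frac9{10},\frac9{10})}|\nabla w^\phi|\le C\delta .$$
Hence there is $s\in(\frac\eta2,\eta)$ such that $R:=(a-s,b+s)\times(-\frac45-s,\frac45+s)$ satisfies
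$$\Big|\int_R\det\nabla w^\phi\Big|\le\Big(\int_{\partial R}|\nabla w^\phi|\Big)^2\le C\delta^2 .$$
Let $\mathsf e:=\int_R|\nabla w|^2$ and $\mathsf b:=\int_R\det B^\phi$. Since $|B^\phi-\nabla w^\phi|\le\Delta$, we get $\mathsf b\le C\delta^2+C\delta\sqrt{\mathsf e}$.

By \eqref{minors}, the complexification of $V$ contains no matrix of rank one. Under this condition Smith's coercive inequality \cite{Smi} states that
$$\|z\|_{W^{1,2}(R)}\le C\big(\|\dist(\nabla z,V)\|_{L^2(R)}+\|z\|_{L^2(R)}\big).$$
Equating mixed derivatives, we see that on a connected open set
\begin{equation}\label{kernel}
\nabla z\in V\quad\Longleftrightarrow\quad\nabla z(x)=\mathsf L(t,s',y+rx)\ \text{ for some constants }t,s',r\in\R,\ y\in\R^2 .
\end{equation}
These maps are polynomials. By the usual compactness argument, the last norm in Smith's inequality may therefore be taken on $R\cap\mathcal C$ only, with a constant that is uniform in $s$. We apply this to $z=w^\pi$. By the second inequality in \eqref{key}, $\int_R|\nabla w^\pi|^2\le C(\mathsf b+\delta^2)$. By the first,
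$$\mathsf e\le C(\mathsf b+\delta^2)\le C\delta^2+C\delta\sqrt{\mathsf e}.$$
Thus $\mathsf e\le C\delta^2$.
\end{proof}

The constant in Lemma \ref{rigid} is large, so the lemma cannot simply be iterated. We gain a small factor by the choice of the integrand. Let $\omega\ge0$ be a smooth $0$-homogeneous function on $\R^{48\times2}\setminus\{0\}$ whose zero set is exactly
$$\{t\nabla U(x,\tau):\ t>0,\ \tfrac32\le|x|\le2,\ \tau\in J_2\}.$$
Then
\begin{equation}\label{stiff}
\omega(\nabla U(x,\tau))>0\qquad\text{for }2<|x|<3,\ \tau\in J_2 .
\end{equation}
Indeed, suppose that $\nabla U(x',\tau')=t\nabla U(x,\tau)$ with $\frac32\le|x'|\le2$ and $\tau'\in J_2$, and let $x\in Z_i$. The block $\phi_i$ shows that $x'$ lies in a copy of $Z_i^3$. The block $\pi_i$ then shows that $x'=S_Ix$ or $S_jx'=x$. Neither point is in $Q_{1/4}$, so $x'=x$, which is impossible.

By Lemma \ref{cone}(d), $\dist^2(\cdot,\K)$ is smooth in a conical neighborhood of $\K_0\setminus\{0\}$. Let $\chi$ be a smooth $0$-homogeneous cut-off function supported in this neighborhood and equal to $1$ near $\K_0\setminus\{0\}$. For $h\in\mathbb N$, let $W_h$ be given by Proposition \ref{integrand} for
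$$f=(1+h\omega)\big(\chi\dist^2(\cdot,\K)+(1-\chi)|\cdot|^2\big).$$
Then $W_h=0$ on $\K_0$, and by Taylor's formula there is $C_h\ge1$ such that
\begin{equation}\label{Wh}
W_h\ge(1+h\omega)\dist^2(\cdot,\K),\qquad W_h(A+\zeta)\le|\zeta|^2+C_h|\zeta|^3 .
\end{equation}
The second inequality holds for all $\zeta$ and all $A=t\nabla U(x,\tau)$ with $\frac12\le t\le2$, $\frac32\le|x|\le2$, $\tau\in J_2$. Put $\delta_h:=1/(hC_h)$.

Let $\mathcal A_h$ be the class of maps $v\in W^{1,2}(Q_1;\R^{48})$ such that
\begin{equation}\label{close}
\int_{Q_1}W_h(\nabla v)+\min_{\tau\in J_2}\int_{\mathcal C}|v-U(\cdot,\tau)|^2\le\delta_h^2
\end{equation}
and such that, for every disc $B\subset Q_{1/2}$ and every $\tilde v\in v+W^{1,2}_0(B)$,
\begin{equation}\label{almost}
\int_BW_h(\nabla v)\le\int_B\big(W_h(\nabla\tilde v)+\delta_h^3(1+|\nabla\tilde v|^2)\big).
\end{equation}

\begin{Prop}\label{stable}
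The following holds for all large $h$. Given $v\in\mathcal A_h$ and $1\le j\le m$, there are $b\in\R^{48}$, $t\ge a_j/2$ and a homothety $Tx=y+rx$, with $\frac\lambda2\le r\le2\lambda$ and $T(\overline Q_1)\subset S_j(Q_2)$, such that
$$\frac{v\circ T-b}{rt}\in\mathcal A_h .$$
\end{Prop}

\begin{proof}
Since $t\ge1$, condition \eqref{almost} is inherited by the rescaled map, and only \eqref{close} has to be checked. Suppose that the statement fails for a fixed $j$ and for maps $v_h\in\mathcal A_h$ along a sequence $h\to\infty$. We pass to subsequences without comment.

Let $u_h$ be the map $v_h\circ S_j/(\lambda a_j)$ plus a suitable constant, and let $O:=B_3\setminus\overline Q_{1/2}$. By Lemma \ref{rigid} and \eqref{self}, there are $\tau_h\in\varsigma_j(J_2)$ with $\tau_h\to\bar\tau\in\operatorname{int}J_2$ such that
$$w_h:=\delta_h^{-1}\big(u_h-U(\cdot,\tau_h)\big)\rightharpoonup w\quad\text{in }W^{1,2}(O).$$
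Moreover $\int_{B_3}W_h(\nabla u_h)\le C\delta_h^2$, and $u_h$ satisfies \eqref{almost} for discs contained in $B_3$.

\medskip\noindent{\bf Step 1.} {\it Adjusting the parameters.} Let $O'\subset O$ be open and connected, and suppose that
\begin{equation}\label{meas}
\delta_h^{-1}\dist(\nabla u_h,\K)\to0\quad\text{in measure on }O'.
\end{equation}
We claim that there are maps
\begin{equation}\label{Uh}
U_h(x)=b_h+t_hU(y_h+s_hx,\tau_h'),\qquad(b_h,t_h,y_h,s_h,\tau_h')=(0,1,0,1,\tau_h)+O(\delta_h),
\end{equation}
such that $(u_h-U_h)/\delta_h$ converges weakly in $W^{1,2}(O)$ to a map that vanishes on $O'$.

By Lemma \ref{cone}(d), the component of $\nabla w_h$ normal to $\K$ at $\nabla U(x,\tau_h)$ is bounded by $\delta_h^{-1}\dist(\nabla u_h,\K)+C\delta_h|\nabla w_h|^2$. It tends to $0$ in measure on $O'$. So $\nabla w(x)$ is tangent to $\K$ at $\nabla U(x,\bar\tau)$ for a.e. $x\in O'$. The same is true for the derivatives of the family \eqref{Uh} with respect to its parameters, which are the maps
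\begin{equation}\label{jacobi}
\dot b+\dot t\,U+\dot\tau\,\partial_\tau U+\nabla U\,(\dot y+\dot sx),\qquad\text{evaluated at }\tau=\bar\tau .
\end{equation}
On a disc contained in $O'\cap Z_i^1$, the block $\pi$ of \eqref{jacobi} has gradient
$$\mathsf L\big(\dot t+\dot s,\ (\dot t+\dot s)\bar\tau+\dot\tau,\ \dot y+(\dot t+2\dot s)x\big).$$
Since $\nabla w^\pi\in V$, by \eqref{kernel} this equals $\nabla w^\pi$ for exactly one choice of $(\dot t,\dot s,\dot\tau,\dot y)$. A tangent vector to $\K$ is determined by its block $\pi$. So on the disc $w$ coincides with exactly one of the maps \eqref{jacobi}. As $O'$ is connected, the coefficients are the same on all such discs. The claim follows on adding $\delta_h$ times these coefficients to $(0,1,0,1,\tau_h)$.

Note that $\tau_h'\in J_2$ for large $h$. Hence $W_h(\nabla U_h)=0$ a.e. in $B_3$.

\medskip\noindent{\bf Step 2.} {\it Energy decay.} We show that
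\begin{equation}\label{decay}
\int_{B_{3/2}}W_h(\nabla u_h)=o(\delta_h^2).
\end{equation}
We know that $\nabla u_h\to\nabla U(\cdot,\bar\tau)$ in $L^2(O)$. By \eqref{stiff} and the factor $h$ in \eqref{Wh}, condition \eqref{meas} holds for $O'=B_3\setminus\overline B_2$. Let $U_h$ be given by Step 1. Then $z_h:=(u_h-U_h)/\delta_h\rightharpoonup z$ in $W^{1,2}(O)$, and $z=0$ outside $B_2$. For small $\alpha>0$ put
$$e_h(\alpha):=\int_{B_{2-\alpha}\setminus B_{2-2\alpha}}\big(|\nabla z_h|^2+\alpha^{-2}|z_h|^2\big).$$
We have $\lim_{\alpha\to0}\limsup_he_h(\alpha)=0$. For the first term, this is because $|\nabla z_h|^2dx$ converges weakly to a finite measure, whose mass on $\{2-2\alpha\le|x|<2\}$ tends to $0$ with $\alpha$. For the second, use Rellich's theorem and the inequality $\alpha^{-2}\int_{B_2\setminus B_{2-2\alpha}}|z|^2\le C\int_{B_2\setminus B_{2-2\alpha}}|\nabla z|^2$.

Choose $\rho=\rho_h\in(2-2\alpha,2-\alpha)$ with $\int_{\partial B_\rho}(\alpha|\nabla z_h|^2+\alpha^{-1}|z_h|^2)\le e_h(\alpha)$. In polar coordinates on $B_\rho$, define
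$$\hat z_h(r,\vartheta):=\Big(1-\frac{\rho-r}\alpha\Big)_+\fint_{-1}^1z_h\big(\rho,\vartheta+s(\rho-r)\big)\,ds .$$
This map equals $z_h$ on $\partial B_\rho$, and $\int_{B_\rho}|\nabla\hat z_h|^2\le Ce_h(\alpha)$. On each circle $\partial B_r$, the gradient $\nabla\hat z_h$ has $L^2$ norm at most $C_\alpha$ and supremum at most $C_\alpha(\rho-r)^{-1/2}$. Hence $\int_{B_\rho}|\nabla\hat z_h|^3\le C_\alpha$.

For large $h$ we have $\frac32\le|y_h+s_hx|\le2$ on the support of $\hat z_h$. We use $U_h+\delta_h\hat z_h$ as a competitor in \eqref{almost}. By \eqref{Wh},
$$\int_{B_\rho}W_h(\nabla u_h)\le C\delta_h^2e_h(\alpha)+C_\alpha C_h\delta_h^3+C\delta_h^3 .$$
Since $C_h\delta_h=1/h$, we obtain \eqref{decay} by letting $h\to\infty$ and then $\alpha\to0$.

\medskip\noindent{\bf Step 3.} {\it Conclusion.} By \eqref{decay}, condition \eqref{meas} holds for $O'=B_{3/2}\setminus\overline Q_{1/2}$. Step 1 and Rellich's theorem give new maps \eqref{Uh} with $\|u_h-U_h\|_{L^2(O')}=o(\delta_h)$. Now $\overline Q_1\subset B_{3/2}$ and $\overline{\mathcal C}\subset O'$. So for the maps
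$$x\mapsto t_h^{-1}\Big(u_h\Big(\frac{x-y_h}{s_h}\Big)-b_h\Big)$$
the left side of \eqref{close} is $o(\delta_h^2)$. These maps have the required form, with $r=\lambda/s_h$ and $t=a_jt_hs_h$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $k$ so large that
$$s_0:=\frac{\log m}{\log(2/\lambda)}=\frac{2\log(k+1)}{\log(2000k)}>s-(n-2).$$
Fix a large $h$ for which Proposition \ref{stable} holds, and write $W=W_h$ and $\mathcal A=\mathcal A_h$. Since $U(\cdot,\tau)$ is not constant on $\mathcal C$, by \eqref{close} and Poincar\'e's inequality we may assume that
\begin{equation}\label{nondeg}
\int_{Q_1}|\nabla v|^2\ge c\qquad\text{for all }v\in\mathcal A .
\end{equation}

\noindent{\bf Step 1.} {\it The integrand $F$.} A mollification $W'$ of $W$ is nonnegative and uniformly polyconvex, with the same constant as $W$. Let $\chi$ be a cut-off function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and put $\widetilde F:=\chi W'+(1-\chi)W\ge0$. The Hessian of $\widetilde F-W'=(1-\chi)(W-W')$ tends to $0$ uniformly with the scale of the mollification. So we may assume that $\widetilde F$ is uniformly polyconvex. It is smooth, and equals $W$ for $|\xi|\ge2$.

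Write $\xi=(\xi',\xi'')\in\R^{48\times2}\times\R^{48\times(n-2)}$; the variable $\xi''$ is absent if $n=2$. For a vector $y$ put $\widehat F(\xi',y):=|y|^2\widetilde F(\xi'/|y|)$. This equals $W(\xi')$ for $|y|\le|\xi'|/2$. So it is a $2$-homogeneous function of $(\xi',y)$ that is smooth away from the origin. For small $\e>0$ define
$$F(\xi):=\widehat F\big(\xi',\e(1,\xi'')\big)+|\xi''|^2 .$$
Then $F$ is smooth and satisfies (H1) and (H3), with $\mu=1$. For fixed $\xi''$ it is uniformly polyconvex in $\xi'$, with the constant of $\widetilde F$. Furthermore $|D_{\xi'}D_{\xi''}F|\le C\e$ and $D^2_{\xi''}F\ge\mathrm{Id}$. Hence
$$F(A+\zeta)\ge F(A'+\zeta',A'')+D_{\xi''}F(A)\cdot\zeta''-C\e|\zeta'||\zeta''|+\tfrac12|\zeta''|^2,$$
and $F$ is uniformly polyconvex if $\e$ is small. Since $F$ is even and convex in $\xi''$, we have $F(\xi)\ge F(\xi',0)=:F_0(\xi')$. Finally, $|F_0-W|\le C\e^2$. We set $\beta_0:=\e^2$, with $\e$ still to be decreased. The constants below do not depend on $\e$ or $\beta$.

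\medskip\noindent{\bf Step 2.} {\it A planar minimizer.} Let $0<\beta\le\beta_0$, $\Om':=Q_{3/4}$ and $\tau_0\in J_2$. Let $(v,E')$ minimize
$$\mathcal J(v,E'):=\int_{\Om'}\big(F_0(\nabla v)+\beta\chi_{E'}|\nabla v|^2\big)+P(E',\Om')+|\Om'\setminus E'|$$
subject only to $v=U(\cdot,\tau_0)$ on $\partial\Om'$. A minimizer exists by the direct method, since $F_0$ is nonnegative and uniformly polyconvex. Comparison with $(U(\cdot,\tau_0),\Om')$ gives
\begin{equation}\label{small}
\int_{\Om'}W(\nabla v)+P(E',\Om')+|\Om'\setminus E'|\le C\e^2 .
\end{equation}
Extend $v$ to $Q_1$ by $U(\cdot,\tau_0)$. For small $\e$, \eqref{small} implies \eqref{close}, and the minimality of $v$ for fixed $E'$ implies \eqref{almost}. So $v\in\mathcal A$.

We now iterate Proposition \ref{stable}. For each word $I$ we obtain a homothety $T_I$ of ratio $r_I$, a number $t_I\ge1$ and a vector $b_I$ such that $(v\circ T_I-b_I)/(r_It_I)\in\mathcal A$. The squares $Q_I:=T_I(\overline Q_1)$ satisfy $Q_{Ij}\subset T_I(S_j(Q_2))$, and
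$$\tfrac\lambda2r_I\le r_{Ij}\le2\lambda r_I,\qquad t_{Ij}\ge\tfrac12a_jt_I .$$
Let $\Sigma_v:=\bigcap_l\bigcup_{|I|=l}Q_I$, and let $\nu$ be the probability measure on $\Sigma_v$ with $\nu(Q_I)=m^{-|I|}$. Distinct squares of generation $l$ are at distance at least $(\lambda/2)^l$. So $\nu(B_\rho(x))\le C\rho^{s_0}$ for every disc, and sets of positive $\nu$-measure have dimension at least $s_0$. From now on all words are nonempty, so that $Q_I\Subset\Om'$.

\medskip\noindent{\bf Step 3.} {\it Every square $Q_I$ meets $\Om'\setminus E'$ in positive measure.} Suppose that $|Q_I\setminus E'|=0$. Let $I'$ be the word $I$ followed by $l$ letters $1$. Since $(a_1/2)^2\lambda/2=2$, we have $t_{I'}^2r_{I'}\ge2^lr_I$. Comparing $E'$ with $E'\setminus Q_{I'}$ and using \eqref{nondeg}, we get
$$c\,\beta\,t_{I'}^2r_{I'}^2\le\beta\int_{Q_{I'}}|\nabla v|^2\le P(Q_{I'})+|Q_{I'}|\le Cr_{I'} .$$
This is false for large $l$.

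\medskip\noindent{\bf Step 4.} {\it The set $E'$ has density one on much of $\Sigma_v$.} Let $\theta_I:=|Q_I\setminus E'|/|Q_I|$. By Poincar\'e's inequality,
$$|\theta_{Ij}-\theta_I|+\min\{\theta_I,1-\theta_I\}\le C\,P(E',Q_I)/r_I .$$
For $x\in\Sigma_v$, let $I_l(x)$ be the word of length $l$ whose square contains $x$. Since $m\lambda\ge4$,
$$\int\sum_{l\ge1}\frac{P(E',Q_{I_l(x)})}{r_{I_l(x)}}\,d\nu(x)\le P(E',\Om')\sum_{l\ge1}\Big(\frac2{m\lambda}\Big)^l\le P(E',\Om').$$
Hence $\theta_{I_l(x)}$ converges for $\nu$-a.e. $x$ to a limit $\theta(x)\in\{0,1\}$. By \eqref{small},
$$\int\theta\,d\nu\le C\big(|\Om'\setminus E'|+P(E',\Om')\big)\le C\e^2 .$$
So, for small $\e$, the set $\Sigma':=\{\theta=0\}$ has positive $\nu$-measure, and $\dim_\Ha\Sigma'\ge s_0$.

Let $x\in\Sigma'$. For $I=I_l(x)$ we have $B_{r_I/2}(x)\subset Q_I$, and consecutive radii $r_I$ are comparable. Thus $E'$ has density $1$ at $x$, and $x\notin\partial^*E'$. On the other hand, by Step 3 every neighborhood of $x$ meets the complement of $E'$ in positive measure. Therefore $\Sigma'\subset\partial E'\setminus\partial^*E'$. In particular $0<|E'|<|\Om'|$.

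\medskip\noindent{\bf Step 5.} {\it Conclusion.} Set
$$\Om:=\Om'\times(0,1)^{n-2},\qquad E:=E'\times(0,1)^{n-2},\qquad u(x',x''):=v(x'),$$
and take $u_0:=u$ and $d:=|E|$. Let $(w,A)$ be admissible for (P). We slice with respect to $x''$, and use the inequalities $F(\xi)\ge F_0(\xi')$ and $P(A,\Om)\ge\int P(A_{x''},\Om')\,dx''$. This gives
$$\mathcal I(w,A)+|\Om\setminus A|\ge\int_{(0,1)^{n-2}}\mathcal J\big(w(\cdot,x''),A_{x''}\big)\,dx''\ge\mathcal J(v,E')=\mathcal I(u,E)+|\Om\setminus E| .$$
Since $|A|=|E|$, the pair $(u,E)$ is a minimizer of (P). The set $(\partial E\setminus\partial^*E)\cap\Om$ contains $\Sigma'\times(0,1)^{n-2}$, which has dimension at least $s_0+n-2>s$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} L. Ambrosio \& G. Buttazzo, {\em An optimal design problem with perimeter penalization}. Calc. Var. PDE {\bf 1}, 55--69 (1993).
\bibitem{AR} A. Arroyo-Rabasa, {\em Regularity for free interface variational problems in a general class of gradients}. arXiv:1603.00940.
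\bibitem{BK} S.-S. Byun \& Y. Kim, {\em Elliptic equations with measurable nonlinearities}. Adv. Math. {\bf 288} (2016).
\bibitem{CEL} M. Carozza, L. Esposito \& L. Lamberti, {\em Quasiconvex bulk and surface energies: $C^{1,\alpha}$ regularity}. Adv. Nonlinear Anal. {\bf 13} (2024).
\bibitem{CFP} M. Carozza, I. Fonseca \& A. Passarelli di Napoli, {\em Regularity results for an optimal design problem with a volume constraint}. ESAIM Control Optim. Calc. Var. {\bf 20}, 460--487 (2014); arXiv:1504.03959.
\bibitem{CFP2} M. Carozza, I. Fonseca \& A. Passarelli di Napoli, {\em Regularity results for an optimal design problem with quasiconvex bulk energies}. Calc. Var. PDE {\bf 57} (2018).
\bibitem{CKV} M. Chipot, D. Kinderlehrer \& G. Vergara-Caffarelli, {\em Smoothness of linear laminates}. Arch. Rational Mech. Anal. {\bf 96}, 81--96 (1986).
\bibitem{Dac} B. Dacorogna, {\em Direct Methods in the Calculus of Variations}. Second edition, Springer (2008).
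\bibitem{DKMS} C. De Filippis, J. Kristensen, G. Mingione \& A. Strong, {\em The singular set of minima of multiple integrals}. arXiv:2609.11546.
\bibitem{DF} G. De Philippis \& A. Figalli, {\em A note on the dimension of the singular set in free interface problems}. Differential Integral Equations {\bf 28} (2015); arXiv:1405.7827.
\bibitem{EF} L. Esposito \& N. Fusco, {\em A remark on a free interface problem with volume constraint}. J. Convex Anal. {\bf 18}, 417--426 (2011).
\bibitem{EL} L. Esposito \& L. Lamberti, {\em Regularity results for an optimal design problem with lower order terms}. arXiv:2111.07197.
\bibitem{EG} L.C. Evans \& R.F. Gariepy, {\em Measure Theory and Fine Properties of Functions}. CRC Press (1992).
\bibitem{FF} I. Fonseca \& N. Fusco, {\em Regularity results for anisotropic image segmentation models}. Ann. Sc. Norm. Super. Pisa {\bf 24}, 463--499 (1997).
\bibitem{FJ} N. Fusco \& V. Julin, {\em On the regularity of critical and minimal sets of a free interface problem}. Interfaces Free Bound. {\bf 17} (2015); arXiv:1309.6810.
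\bibitem{Giu} E. Giusti, {\em Direct Methods in the Calculus of Variations}. World Scientific (2003).
\bibitem{Giu2} E. Giusti, {\em Minimal Surfaces and Functions of Bounded Variation}. Birkh\"auser (1984).
\bibitem{GT} A. Guerra \& R. Tione, {\em A singular minimizer of a smooth strongly polyconvex functional in two dimensions}. arXiv:2609.32404.
\bibitem{Kim} Y. Kim, {\em Gradient estimates for elliptic equations with measurable nonlinearities}. J. Math. Pures Appl. {\bf 114} (2018).
\bibitem{KM} J. Kristensen \& G. Mingione, {\em The singular set of Lipschitzian minima of multiple integrals}. Arch. Rational Mech. Anal. {\bf 184}, 341--369 (2007).
\bibitem{LU} O.A. Ladyzhenskaya \& N.N. Ural'tseva, {\em Linear and Quasilinear Elliptic Equations}. Academic Press (1968).
\bibitem{Lam} L. Lamberti, {\em A regularity result for minimal configurations of a free interface problem}. cvgmt paper 5069 (2021).
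\bibitem{LL} L. Lamberti \& A. Lemenant, {\em Quantitative regularity properties for the optimal design problem}. cvgmt paper 7138 (2025).
\bibitem{Lar} C.J. Larsen, {\em Regularity of components in optimal design problems with perimeter penalization}. Calc. Var. PDE {\bf 16}, 17--29 (2003).
\bibitem{Lin} F.H. Lin, {\em Variational problems with free interfaces}. Calc. Var. PDE {\bf 1}, 149--168 (1993).
\bibitem{LK} F.H. Lin \& R.V. Kohn, {\em Partial regularity for optimal design problems involving both bulk and surface energies}. Chin. Ann. Math. Ser. B {\bf 20}, 137--158 (1999).
\bibitem{MS} C. Mooney \& O. Savin, {\em Some singular minimizers in low dimensions in the calculus of variations}. Arch. Rational Mech. Anal. {\bf 221}, 1--22 (2016).
\bibitem{Mul} S. M\"uller, {\em Variational models for microstructure and phase transitions}. Lecture Notes in Math. {\bf 1713}, 85--210, Springer (1999).
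\bibitem{Smi} K.T. Smith, {\em Formulas to represent functions by their derivatives}. Math. Ann. {\bf 188}, 53--77 (1970).
\bibitem{SY} V. \v Sver\'ak \& X. Yan, {\em Non-Lipschitz minimizers of smooth uniformly convex functionals}. Proc. Natl. Acad. Sci. USA {\bf 99}, 15269--15276 (2002).
\bibitem{Tam} I. Tamanini, {\em Boundaries of Caccioppoli sets with H\"older-continuous normal vector}. J. Reine Angew. Math. {\bf 334}, 27--39 (1982).
\end{thebibliography}
\end{document}
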